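\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amssymb,array}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{propABC}{Proposition}
\renewcommand{\thepropABC}{\Alph{propABC}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\Hn}{\mathbb H}
\newcommand{\MM}{\mathbb M}
\newcommand{\ps}{p_{\mathsf S}}
\newcommand{\pc}{p_{\mathsf C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Polyharmonic equations on Carnot groups]{Existence and non-existence results for polyharmonic equations on Carnot groups, with the sharp Sobolev threshold for integer exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

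\begin{abstract}
Let $\Delta$ be a sub-Laplacian on a Carnot group of homogeneous dimension $Q>2m$. We show that the Lane--Emden system $(-\Delta)^mu=v^p$, $(-\Delta)^mv=u^q$ with positive integer exponents, $pq>1$, has a positive entire solution if and only if
\[
\frac1{p+1}+\frac1{q+1}\leqslant\frac{Q-2m}{Q}.
\]
This holds on all Heisenberg groups, all free groups of step two and all groups of unipotent triangular matrices. No symmetry, boundedness or decay is assumed. The proof of non-existence turns a solution into a random electrical network on a tree, where Foster's identity takes the place of Pohozaev's. Existence holds for real exponents on every Carnot group. On every Carnot group with at least three generators, we also decide whether $\Delta^mu=\pm u^\alpha$ has a positive solution for each real $\alpha$ outside the open interval between the Serrin and Sobolev exponents.
\end{abstract}

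\maketitle

\section{Introduction}

This paper deals with entire solutions of the equations
\begin{equation}\label{eqMAIN}
\Delta^mu=\pm u^\alpha\quad\text{in }\G
\end{equation}
and of the system
\begin{equation}\label{eqSYS}
(-\Delta)^mu=v^p,\qquad(-\Delta)^mv=u^q\quad\text{in }\G .
\end{equation}
Here $\G$ is a Carnot group with Lie algebra $\mathfrak g=V_1\oplus\dots\oplus V_s$ and homogeneous dimension $Q=\sum_jj\dim V_j\geqslant3$. The left-invariant fields $X_1,\dots,X_k$ form a basis of $V_1$, and $\Delta=\sum_iX_i^2$. The main example is the Heisenberg group $\Hn^n$, for which $k=2n$ and $Q=2n+2$.

For $\G=\R^n$, Ng\^o, Nguyen, Phan and Ye \cite{NNPY} found all $m$, $n$ and $\alpha\in\R$ for which \eqref{eqMAIN} has a positive solution. Optimal results of this kind matter because they are the input of the rescaling method for universal and a priori bounds \cite{PQS}. On $\Hn^n$, the equation with $m=1$ and critical exponent is the CR Yamabe equation \cite{JL}.

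The Euclidean classification relies on spherical means, on radial differential equations, and on moving planes combined with the Kelvin transform. None of these applies to general solutions on $\Hn^n$. The sub-Laplacian does not reduce to an ordinary differential operator, there are no reflections across hyperplanes, and $\Delta^m$ is not CR covariant for $m\geqslant2$. The hardest question is whether the Sobolev exponent is still the threshold for existence.

We prove that it is, at every order and on every Heisenberg group, when the exponents are integers. We also treat all real exponents outside the Serrin--Sobolev interval, on general Carnot groups. The classification is therefore not complete: non-integer exponents inside that interval are reached only when they are close to an integer.

Section \ref{secMain} reviews earlier work and states the results. Section \ref{secPre} develops substitutes for spherical means and describes a Gaussian structure of the Riesz kernels. The theorems are proved in Section \ref{secProof}, and Section \ref{secReal} concerns non-integer exponents.

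\section{Statement of main results}\label{secMain}

By a solution we mean a continuous function, or pair of functions, satisfying the equations in the sense of distributions. Positive solutions are smooth by subelliptic regularity. We put
\[
\pc=\frac{Q}{Q-2m},\qquad\ps=\frac{Q+2m}{Q-2m}\quad\text{if }Q>2m,
\]
and $\pc=\ps=\infty$ otherwise. We agree that $0^0=1$, and that $-1/(m-1)=-\infty$ if $m=1$.

\subsection{Some known results}

The Euclidean classification reads as follows.

\begin{propABC}[\cite{NNPY}]\label{propA}
Let $\G=\R^n$ with $n\geqslant3$.
\begin{itemize}
\item[(i)] $\Delta^mu=-u^\alpha$ has a positive solution exactly when $\alpha<-1/(m-1)$, or $m$ is odd and $\alpha\geqslant\ps$.
\item[(ii)] $\Delta^mu=u^\alpha$ has a positive solution exactly when $\alpha\leqslant1$, or $m$ is even and $\alpha\geqslant\ps$.
\end{itemize}
\end{propABC}

This incorporates the Liouville theorems of Gidas and Spruck \cite{GS}, Lin \cite{Lin}, and Wei and Xu \cite{WX}, as well as the existence results of \cite{KNS,LGZ}. For \eqref{eqSYS}, the expected range of non-existence is
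\begin{equation}\label{sub}
\kappa:=\frac1{p+1}+\frac1{q+1}>\frac{Q-2m}Q .
\end{equation}
In $\R^n$ this is the Lane--Emden conjecture. It was recently proved by OpenAI \cite{OAI} for $m=1$, see also Mitidieri \cite{Mit}, and by Le \cite{Le} for higher orders. These proofs use that the kernel, restricted to a pair of parallel lines or of rays, is an even decreasing function.

On $\Hn^n$, the works known to us on the Sobolev threshold for \eqref{eqMAIN} and \eqref{eqSYS} concern $m=1$. For $-\Delta u=u^\alpha$, non-existence is due to Birindelli, Capuzzo Dolcetta and Cutr\`\i\ \cite{BCC} when $1<\alpha\leqslant\pc$. For $1<\alpha<\ps$ it was obtained by Birindelli and Prajapat \cite{BP} for cylindrical solutions, and by Ma and Ou \cite{MO} in general, through a generalization of the Jerison--Lee identity.

For the second order system, Wang and Zhang \cite{WZ} proved non-existence under \eqref{sub} and the extra condition $2(\max\{p,q\}+1)/(pq-1)\geqslant Q-3$, which is automatic on $\Hn^1$. They also explain why the Euclidean argument does not carry over. Solutions with Hopf circle symmetry are treated in \cite{Hopf}, and \cite{High} is a further study of the second order system. We claim no novelty for non-existence on $\Hn^n$ when $m=1$.

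\subsection{Results for the Lane--Emden system}

We shall use the following class of groups.

\begin{definition}
The group $\G$, with its basis $X_1,\dots,X_k$, is \emph{multilinear} if $\mathfrak g$ has a Lie algebra grading by $\mathbb Z^M$, for some $M$, such that each $X_i$ is homogeneous of degree one of the unit vectors $e_1,\dots,e_M$, and only degrees in $\{0,1\}^M$ occur.
\end{definition}

Every Heisenberg group is multilinear, whatever the sub-Laplacian. Indeed, after an orthogonal change of basis the only non-zero brackets are $[X_j,X_{n+j}]=\lambda_jT$, and we give $X_j$, $X_{n+j}$, $T$ the degrees $e_1$, $e_2$, $e_1+e_2$. Free groups of step two are multilinear, with $X_i$ of degree $e_i$. So are the groups of unipotent upper triangular matrices with $X_i=E_{i,i+1}$, whose step is arbitrary.

\begin{theorem}\label{thmSys}
Let $Q>2m$, $p,q\geqslant1$ and $pq>1$.
\begin{itemize}
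\item[(i)] If $\G$ is multilinear, $p$ and $q$ are integers, and \eqref{sub} holds, then \eqref{eqSYS} has no non-trivial non-negative solution.
\item[(ii)] If \eqref{sub} fails, then \eqref{eqSYS} has a bounded positive solution. Here $\G$ is any Carnot group and $p,q$ are real.
\end{itemize}
\end{theorem}

Part (i) is the main result. We prove it for Riesz potentials of every real order $0<a<Q$; see Proposition \ref{proSub}.

\subsection{Results for $\Delta^mu=\pm u^\alpha$}

\begin{theorem}\label{thmEq}
Let $\G$ be a Carnot group with $k\geqslant3$, and let $m\geqslant1$ and $\alpha\in\R$. If $\pc<\alpha<\ps$, assume in addition that $\G$ is multilinear and $\alpha$ is an integer. Then:
\begin{itemize}
\item[(i)] $\Delta^mu=-u^\alpha$ has a positive solution if and only if $\alpha<-1/(m-1)$, or $m$ is odd and $\alpha\geqslant\ps$.
\item[(ii)] $\Delta^mu=u^\alpha$ has a positive solution if and only if $\alpha\leqslant1$, or $m$ is even and $\alpha\geqslant\ps$.
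\end{itemize}
For $\alpha\geqslant0$ the same conditions govern non-trivial non-negative solutions, and for $\alpha>1$ all such solutions are positive.
\end{theorem}

For example, $(-\Delta)^mu=u^2$ has a positive solution on $\Hn^n$ if and only if $n\geqslant3m-1$, while test functions give non-existence only for $n\leqslant2m-1$. The hypothesis $k\geqslant3$ is used only for existence in (i) when $\alpha<-1/(m-1)$. Table \ref{tab} shows where each case is proved.

\begin{table}[ht]\small
\begin{tabular}{l|c|c|c|c|c}
\hline
sign, $m$&$\alpha<\frac{-1}{m-1}$&$\frac{-1}{m-1}\leqslant\alpha\leqslant1$&$1<\alpha\leqslant\pc$&$\pc<\alpha<\ps$&$\alpha\geqslant\ps$\\
\hline
$-$, even&YES&NO&NO&NO&NO\\
$-$, odd&YES&NO&NO&NO$^*$&YES\\
$+$, odd&YES&YES&NO&NO&NO\\
$+$, even&YES&YES&NO&NO$^*$&YES\\
\hline
Props.&\ref{proLift}&\ref{proLow}, \ref{proLift}&\ref{proEasy}&\ref{proEasy}, \ref{proSub}&\ref{proEasy}, \ref{proEx}\\
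\hline
\end{tabular}
\medskip
\caption{Positive solutions of \eqref{eqMAIN}. A star means that $\G$ is multilinear and $\alpha$ is an integer.}\label{tab}
\end{table}

Let us describe the proof of Theorem \ref{thmSys}(i). For integer exponents, a solution defines a Markov chain indexed by the tree with degrees $q+1$ and $p+1$. After a suitable conditioning, $d$ of the coordinates form a Gaussian free field on this tree; on $\Hn^n$ they are $(y,t)$, and $d=n+1$. Each vertex distributes an energy $d$ among its edges, so an edge receives at least $d\kappa$ on average. Adding these inequalities over several conditionings gives $Q-2m\geqslant Q\kappa$.

Several ideas are borrowed. Trees have represented polynomial nonlinearities since McKean \cite{McK}. The distribution of energy is a matrix form of Foster's identity \cite{Fos}, in the version that gives mean degree two to the wired spanning forest \cite{BLPS}. The conditional Gaussian law of the stochastic area is classical, and Gaussian representations of Euclidean kernels appear in \cite{GNTW}. The measure $\mu$ below and the final cut-off argument are adapted from \cite{OAI}.

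\section{Preliminaries}\label{secPre}

We write $\delta_r$ for the dilations, $|x^{-1}y|$ for the Carnot--Carath\'eodory distance, $B_r(x)$ for its balls, $B_r=B_r(0)$, and $\nabla=(X_1,\dots,X_k)$. The average of $u$ over the ball $B_R$ is $\overline u(R)$. We fix $\chi\in C_c^\infty(B_1)$ with $0\leqslant\chi\leqslant1$ and $\chi=1$ on $B_{1/2}$. The letters $c,C$ denote positive constants that may vary.

The heat kernel $h_\tau$ satisfies $h_\tau(x^{-1})=h_\tau(x)$, $h_{r^2\tau}(\delta_rx)=r^{-Q}h_\tau(x)$ and
\begin{equation}\label{gauss}
h_\tau(x)\geqslant c\tau^{-Q/2}e^{-C|x|^2/\tau},\qquad|\nabla^jh_\tau(x)|\leqslant C_j\tau^{-(Q+j)/2}e^{-c|x|^2/\tau};
\end{equation}
see \cite{Fol} and \cite[Chapter IV]{VSC}. Put $P_\tau f(x)=\int h_\tau(x^{-1}y)f(y)\,dy$. For $0<a<Q$, put
\[
K_a=\frac1{\Gamma(a/2)}\int_0^\infty\tau^{a/2-1}h_\tau\,d\tau,\qquad I_af(x)=\int K_a(x^{-1}y)f(y)\,dy.
\]
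Away from the origin, $K_a$ is smooth, positive and homogeneous of degree $a-Q$.

We also use interior regularity \cite[Theorem 6.1]{Fol}: if $\Delta w$ belongs locally to the H\"older class $\Gamma^\beta$, then $w$ belongs locally to $\Gamma^{\beta+2}$. The corresponding interior estimates follow from the closed graph theorem.

The first two lemmas replace Pizzetti's formula.

\begin{lemma}\label{lemDoub}
Let $u,f\geqslant0$ be continuous and $\Delta^mu=-f$ in $\G$. Then, with $C=C(\G,m)$,
\[
\int_{B_{2r}(x)}u\leqslant C\int_{B_r(x)}u\qquad\text{for all }x\in\G,\ r>0 .
\]
\end{lemma}

\begin{proof}
Adding a constant that tends to zero, we may assume $u>0$. Write $F(x,r)=\int_{B_r(x)}u$. Fix $0\leqslant\varphi\in C_c^\infty(B_1)$ with $\int\varphi=1$, and set
\[
\Phi_\tau=\int_0^\tau\frac{(\tau-t)^{m-1}}{(m-1)!}P_t\varphi\,dt\geqslant0 .
\]
By Taylor's formula, $\Delta^m\Phi_\tau=P_\tau\varphi-\sum_{j<m}\frac{\tau^j}{j!}\Delta^j\varphi$. Let $A\geqslant4$ be an integer and $\chi_A=\chi\circ\delta_{1/A}$. By \eqref{gauss}, we have $|\nabla^j\Phi_\tau|\leqslant C\tau^me^{-c_1A^2/\tau}$ outside $B_{A/2}$ for $j\leqslant2m$. Testing the equation with $\chi_A\Phi_\tau$ therefore gives
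\begin{equation}\label{master}
\int\chi_A\,(uP_\tau\varphi+f\Phi_\tau)\leqslant C(1+\tau)^{m-1}F(0,1)+C\tau^me^{-c_1A^2/\tau}F(0,A),
\end{equation}
with constants independent of $A$ and $\tau$. For $\tau\leqslant1$ we have $P_\tau\varphi\geqslant e^{-C/\tau}$ on $B_2$, so that
\[
F(0,2)\leqslant e^{C/\tau}\big(F(0,1)+e^{-c_1A^2/\tau}F(0,A)\big).
\]
Choose $1/\tau=1+(c_1A^2)^{-1}\log(F(0,A)/F(0,1))$. After a translation and a dilation we obtain
\begin{equation}\label{three}
N(x,r):=\log\frac{F(x,2r)}{F(x,r)}\leqslant C+\frac C{A^2}\log\frac{F(x,Ar)}{F(x,r)} .
\end{equation}

Let $S$ be the supremum of $N(\cdot,r/2)$ over $B_{Ar}(x)$. A minimizing geodesic from $x$ to $y\in B_{Ar}(x)$ splits into $2A$ steps of length at most $r/2$. Along each step, $F(\cdot,r/2)$ grows at most by the factor $e^S$. Hence $F(y,r/2)\leqslant e^{2AS}F(x,r)$. Since $CA^Q$ such balls $B_{r/2}(y)$ cover $B_{Ar}(x)$, the last logarithm in \eqref{three} is at most $2AS+\log(CA^Q)$.

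Fixing $A$ large, we get $N(x,r)\leqslant C_1+S/2$. By iteration,
\[
N(x,r)\leqslant2C_1+2^{-j}\sup_{B_{2Ar}(x)}N(\cdot,2^{-j}r).
\]
The supremum is bounded in $j$ because $u$ is positive and continuous. Thus $N(x,r)\leqslant2C_1$.
\end{proof}

\begin{lemma}\label{lemGrowth}
Let $u,f$ be as in Lemma \ref{lemDoub}, and $\ell=Q/(Q-1)$. Then $\int_1^\infty\overline f(R)R\,dR<\infty$, and for $R\geqslant1$,
\[
\overline u(R)\leqslant CR^{2m-2},\qquad\overline f(R)\leqslant CR^{-2m}\overline u(R),\qquad\big(\overline{u^\ell}(R)\big)^{1/\ell}\leqslant C\overline u(R).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lemDoub}, $F(0,A)$ grows at most polynomially. Letting $A\to\infty$ in \eqref{master}, we find $\int(uP_\tau\varphi+f\Phi_\tau)\leqslant C\tau^{m-1}$ for $\tau\geqslant1$. Since $P_{R^2}\varphi\geqslant cR^{-Q}$ on $B_R$, the bound on $\overline u$ follows. Dividing by $\tau^{m-1}$ and letting $\tau\to\infty$ gives $\int_0^\infty\!\int fP_t\varphi\,dx\,dt<\infty$, which implies the first claim. The bound on $\overline f$ follows by testing with $\chi\circ\delta_{1/2R}$ and using Lemma \ref{lemDoub}.

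For the last bound, let $\mathcal E=\chi\int_0^1\frac{t^{m-1}}{(m-1)!}h_t\,dt$. Then $\mathcal E\in L^\ell$, because $\|h_t\|_\ell=Ct^{-1/2}$. Integration by parts in $t$ shows that $(-\Delta)^m\mathcal E$ is the Dirac mass plus a bounded function supported in $B_1$. Testing the equation with $\psi*\mathcal E$, $\psi\in C_c^\infty$, we get
\[
u(x)\leqslant C\int_{B_1(x)}u+\int\mathcal E(x^{-1}y)f(y)\,dy\quad\text{for a.e. }x.
\]
Hence $\|u\|_{L^\ell(B_1)}\leqslant C\int_{B_2}(u+f)$. It remains to rescale, and to use the bound on $\overline f$ and Lemma \ref{lemDoub}.
\end{proof}

For $pq>1$ and $a>0$ we put
\[
\gamma_1=\frac{a(p+1)}{pq-1},\qquad\gamma_2=\frac{a(q+1)}{pq-1},
\]
so that $q\gamma_1=\gamma_2+a$ and $p\gamma_2=\gamma_1+a$. The scaling
\begin{equation}\label{scale}
(u,v)\mapsto(R^{\gamma_1}u\circ\delta_R,\ R^{\gamma_2}v\circ\delta_R)
\end{equation}
preserves \eqref{eqSYS} when $a=2m$. For $a<Q$ it also preserves the system
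\begin{equation}\label{eqINT}
u=I_a(v^p),\qquad v=I_a(u^q).
\end{equation}

\begin{lemma}\label{lemRep}
Let $p,q\geqslant1$, $pq>1$ and $\varsigma=\pm1$. Suppose that $(-\Delta)^mu=\varsigma v^p$, $(-\Delta)^mv=\varsigma u^q$ has a non-trivial non-negative solution. Then $\varsigma=1$ and $Q>2m$, and $(u,v)$ is a positive solution of \eqref{eqINT} with $a=2m$.
\end{lemma}

\begin{proof}
We start with the test function method of \cite{MP}. Let $a=2m$, $J_1=\int v^p\chi^{2m+\gamma_1}$ and $J_2=\int u^q\chi^{2m+\gamma_2}$. Then $J_1\leqslant C\int u\chi^{\gamma_1}\leqslant CJ_2^{1/q}$, and likewise $J_2\leqslant CJ_1^{1/p}$. So $J_1,J_2\leqslant C$, and by \eqref{scale},
\begin{equation}\label{decay}
\overline{u^q}(R)\leqslant CR^{-q\gamma_1},\qquad\overline{v^p}(R)\leqslant CR^{-p\gamma_2}.
\end{equation}
For $0\leqslant\varphi\in C_c^\infty$, $\varphi\ne0$, let $\Psi_\tau=\int_0^\tau\frac{t^{m-1}}{(m-1)!}P_t\varphi\,dt$. By \eqref{gauss} and \eqref{decay}, this is an admissible test function. Taylor's formula gives
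\[
\int u\varphi=\varsigma\int v^p\Psi_\tau+\sum_{j<m}\frac{\tau^j}{j!}\int u\,(-\Delta)^jP_\tau\varphi .
\]
For $\tau\geqslant1$ the sum is bounded by $C\tau^{-Q/2}\int ue^{-c|x|^2/\tau}$, which tends to zero because $\overline u(R)\to0$. Hence $\int u\varphi=\varsigma\int v^p\Psi_\infty$, and similarly $\int v\varphi=\varsigma\int u^q\Psi_\infty$.

If $\varsigma=-1$, this forces $u=v=0$. The same is true if $Q\leqslant2m$, since then $\Psi_\infty\equiv\infty$. Otherwise $\Psi_\infty=I_{2m}\varphi$, and \eqref{eqINT} holds almost everywhere. The potentials are continuous by \eqref{decay}, so \eqref{eqINT} holds everywhere, and positivity follows.
\end{proof}

\begin{lemma}\label{lemMass}
Let $p,q\geqslant1$ and $pq>1$. Every positive solution of \eqref{eqINT} satisfies
\[
r^{a-Q}\int_{B_r(x)}v^p+\int_{|x^{-1}y|\geqslant r}K_a(x^{-1}y)v^p(y)\,dy\leqslant Cr^{-\gamma_1},
\]
and the same holds for $u^q$ with $\gamma_2$. The constant does not depend on $x$, $r$ or the solution.
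\end{lemma}

\begin{proof}
Let $A_1=r^{a-Q}\int_{B_r(x)}v^p$ and $A_2=r^{a-Q}\int_{B_r(x)}u^q$. On $B_r(x)$ we have $u\geqslant cA_1$ and $v\geqslant cA_2$. Thus $A_2\geqslant cr^aA_1^q$ and $A_1\geqslant cr^aA_2^p$, whence $A_i\leqslant Cr^{-\gamma_i}$. Summation over dyadic annuli bounds the tails.
\end{proof}

Now let $\G$ be multilinear. We may assume that each degree $e_\nu$ occurs. Fix $\nu\in\{1,\dots,M\}$. Let $\mathfrak a$ and $\mathfrak h$ be the sums of the homogeneous components whose degree has $\nu$-th entry $1$ and $0$, respectively. Then $\mathfrak a$ is an abelian ideal, of dimension $d=d_\nu$ say. The subalgebra $\mathfrak h$ is generated by the $X_i$ that it contains.

Each $x\in\G$ is uniquely written as $\exp(Y)\xi$, with $Y\in\mathfrak a\simeq\R^d$ and $\xi\in H=\exp\mathfrak h$. We write $x=(Y,\xi)$, and the Haar measure is $dY\,d\xi$. The maps $\delta^\nu_r(Y,\xi)=(rY,\xi)$ are automorphisms, and $\delta_r=\delta_r^1\circ\dots\circ\delta_r^M$. Setting $\vartheta_\nu=-Y\cdot\nabla_YK_a/K_a$, we therefore have
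\begin{equation}\label{sums}
\sum_\nu d_\nu=Q,\qquad\sum_\nu\vartheta_\nu=Q-a\quad\text{on }\G\setminus\{0\}.
\end{equation}
Let $g_\Sigma$ denote the centered Gaussian density on $\R^d$ with covariance $\Sigma$.

\begin{lemma}\label{lemGauss}
There are measures $\lambda_\xi(d\xi',d\Sigma)$, with $\xi'\in H$ and $\Sigma$ positive definite, such that $d\xi\,\lambda_\xi(d\xi',d\Sigma)$ is symmetric in $(\xi,\xi')$. Moreover, for $x=(Y,\xi)$, $y=(Y',\xi')$ and $Z=Y'-Y$,
\begin{align}
K_a(x^{-1}y)\,dy&=\int_\Sigma g_\Sigma(Z)\,dY'\lambda_\xi(d\xi',d\Sigma),\label{mix1}\\
(\vartheta_\nu K_a)(x^{-1}y)\,dy&=\int_\Sigma(Z\cdot\Sigma^{-1}Z)\,g_\Sigma(Z)\,dY'\lambda_\xi(d\xi',d\Sigma).\label{mix2}
\end{align}
In particular, $0\leqslant\vartheta_\nu\leqslant Q$.
\end{lemma}

\begin{proof}
For $X_i\in\mathfrak a$ put $b_i(\xi)=\Ad(\xi)X_i\in\R^d$. In our coordinates,
\[
\Delta=\Delta_H+\sum_{X_i\in\mathfrak a}(b_i(\xi)\cdot\nabla_Y)^2,
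\]
where $\Delta_H$ is the sub-Laplacian of $H$. The diffusion generated by $\Delta$ thus consists of the diffusion $\xi_t$ generated by $\Delta_H$ and of $Y_\tau=Y+\sqrt2\sum_i\int_0^\tau b_i(\xi_t)\,dW^i_t$, where $W$ is an independent Brownian motion. Given the path $(\xi_t)$, the vector $Y_\tau-Y$ is a centered Gaussian with covariance
\[
\Sigma_\tau=2\sum_i\int_0^\tau b_i(\xi_t)\otimes b_i(\xi_t)\,dt .
\]

The vectors $b_i(\xi)$, $\xi\in H$, span $\mathfrak a$, because their span plus $\mathfrak h$ is a subalgebra containing all generators. So for some indices $i_1,\dots,i_d$, the polynomial $\det(b_{i_1}(\xi^1),\dots,b_{i_d}(\xi^d))$ on $H^d$ is not zero. Since $(\xi_{\tau/d},\xi_{2\tau/d},\dots,\xi_\tau)$ has a density and paths are continuous, $\Sigma_\tau$ is almost surely positive definite.

Let $\lambda_\xi$ be the integral of the law of $(\xi_\tau,\Sigma_\tau)$, started at $\xi$, against $\tau^{a/2-1}d\tau/\Gamma(a/2)$. Then \eqref{mix1} holds. The symmetry follows because $\xi_t$ is reversible for $d\xi$ and $\Sigma_\tau$ is unchanged by time reversal. Applying $-Z\cdot\nabla_{Y'}$ to \eqref{mix1}, in the sense of distributions on $\{y\ne x\}$, gives \eqref{mix2}. The bounds on $\vartheta_\nu$ follow from \eqref{mix2} and \eqref{sums}.
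\end{proof}

\section{Proof of the main results}\label{secProof}

Theorem \ref{thmSys} follows from Lemma \ref{lemRep} and Propositions \ref{proSub} and \ref{proEx}. Theorem \ref{thmEq} follows from the propositions listed in Table \ref{tab}, together with Lemma \ref{lemRep} for $u=v$.

\subsection{Non-existence results for $\Delta^mu=-u^\alpha$ with $\alpha\leqslant1$}

\begin{proposition}\label{proLow}
The equation $\Delta^mu=-u^\alpha$ has no positive solution if $-1/(m-1)\leqslant\alpha<0$, and no non-trivial non-negative solution if $0\leqslant\alpha\leqslant1$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{lemGrowth} with $f=u^\alpha$. If $\alpha\leqslant0$, Jensen's inequality gives $\overline f(R)\geqslant\overline u(R)^\alpha\geqslant cR^{-2}$. This contradicts $\int_1^\infty\overline f(R)R\,dR<\infty$.

If $0<\alpha\leqslant1$, we interpolate $L^1$ between $L^\alpha$ and $L^\ell$. The last two estimates of the lemma yield
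\[
\overline u(R)^\alpha\leqslant C\overline f(R)\leqslant CR^{-2m}\overline u(R).
\]
Since $\overline u(R)>0$ for large $R$, we get $R^{2m}\leqslant C\overline u(R)^{1-\alpha}\leqslant CR^{2m-2}$, which is impossible.
\end{proof}

\subsection{Non-existence results for $\alpha>1$ on all Carnot groups}

\begin{proposition}\label{proEasy}
The equation $(-\Delta)^mu=\varsigma u^\alpha$ has no non-trivial non-negative solution if $\varsigma=-1$ and $\alpha>1$, or if $\varsigma=1$ and $1<\alpha\leqslant\pc$.
\end{proposition}

\begin{proof}
By Lemma \ref{lemRep}, we may assume $\varsigma=1$, $Q>2m$ and $u=I_{2m}(u^\alpha)$. As $\alpha\leqslant\pc$, estimate \eqref{decay} shows that $u^\alpha\in L^1(\G)$. But $u\geqslant c(1+|x|)^{2m-Q}$, so $u^\alpha\geqslant c(1+|x|)^{-Q}$, a contradiction.
\end{proof}

\subsection{Non-existence results below the Sobolev threshold}

In this subsection $\G$ is multilinear, $0<a<Q$, and $p,q$ are positive integers with $pq>1$. Given a positive solution of \eqref{eqINT}, consider the measure
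\[
d\mu(x,y)=u^q(x)K_a(x^{-1}y)v^p(y)\,dx\,dy .
\]
Its marginals are $u^{q+1}dx$ and $v^{p+1}dy$. For $0\leqslant\eta\in C_c(\G)$, the quantities
\[
E=\int\eta\,u^{q+1}dx,\qquad D=\int|\eta(x)-\eta(y)|\,d\mu
\]
are finite. The next inequality replaces the Pohozaev identity. Its error term involves only differences of $\eta$, with no factor coming from the dilation field.

\begin{proposition}\label{proFoster}
For every $0<\varepsilon<1$,
\[
\big((1-\varepsilon)Q\kappa-(Q-a)\big)E\leqslant\frac{4MQ}{\varepsilon}D .
\]
\end{proposition}

\begin{proof}
By \eqref{sums}, it suffices to fix $\nu$ and to prove, with $d=d_\nu$ and $\vartheta=\vartheta_\nu$, that
\begin{equation}\label{goal}
(1-\varepsilon)\,d\,\kappa E\leqslant\int\eta(x)\vartheta(x^{-1}y)\,d\mu+\frac{4Q}\varepsilon D .
\end{equation}

\smallskip\noindent\textbf{Step 1}. \emph{A measure on a tree.}
For $x=(Y,\xi)$ and $y=(Y',\xi')$, put
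\begin{align*}
\Pi_1(x;dy,d\Sigma)&=\frac{v^p(y)}{u(x)}\,g_\Sigma(Y'-Y)\,dY'\lambda_\xi(d\xi',d\Sigma),\\
\Pi_2(y;dx,d\Sigma)&=\frac{u^q(x)}{v(y)}\,g_\Sigma(Y'-Y)\,dY\lambda_{\xi'}(d\xi,d\Sigma).
\end{align*}
These are probability measures by \eqref{eqINT} and \eqref{mix1}. The symmetry in Lemma \ref{lemGauss} gives
\begin{equation}\label{rev}
u^{q+1}(x)\,dx\,\Pi_1(x;dy,d\Sigma)=v^{p+1}(y)\,dy\,\Pi_2(y;dx,d\Sigma),
\end{equation}
and the $(x,y)$-marginal of this measure is $\mu$.

Let $\mathcal T$ be the infinite tree in which each vertex of type 1 has $q+1$ neighbors, all of type 2, and each vertex of type 2 has $p+1$ neighbors, all of type 1. Fix an edge $o$, and call its endpoints $1$ and $2$ according to their types. The children of a vertex are its neighbors farther from $o$.

We attach a point $x_i=(Y_i,\xi_i)$ to each vertex and a matrix $\Sigma_{ij}$ to each edge. The triple $(x_1,x_2,\Sigma_{12})$ is distributed according to \eqref{rev}. The children $j$ of a vertex $i$ then receive independent pairs $(x_j,\Sigma_{ij})$, with law $\Pi_1(x_i;\cdot)$ or $\Pi_2(x_i;\cdot)$ according to the type of $i$. Finally, each vertex is declared \emph{pinned} with probability $\varepsilon$, independently of everything else. This defines a $\sigma$-finite measure $\MM$. By \eqref{rev}, it has the following properties.
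\begin{itemize}
\item[(a)] The positions of the endpoints of any edge, ordered by type, have distribution $\mu$.
\item[(b)] Given $x_1$, the $q+1$ branches issuing from vertex $1$ are independent and identically distributed. Given $x_2$, the same holds for the $p+1$ branches at vertex $2$.
\end{itemize}

\smallskip\noindent\textbf{Step 2}. \emph{The Gaussian field.}
Let $\mathcal T_N$, $N\geqslant1$, be the subtree of vertices at distance at most $N$ from $\{1,2\}$. An interior vertex $i$ of type 1 contributes one factor $u^q(x_i)$ to the distribution of the data on $\mathcal T_N$, and one factor $1/u(x_i)$ for each of its $q$ children. These factors cancel, and the same happens for type 2. This is where we use that $p$ and $q$ are integers. Apart from the pins, the distribution is therefore
\[
\prod_{\text{leaves }i}w_i(x_i)\prod_{\text{edges }ij}g_{\Sigma_{ij}}(Y_i-Y_j)\prod_idY_i\ \Lambda_N(d\boldsymbol\xi,d\boldsymbol\Sigma),
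\]
where $w_i$ is $u^q$ or $v^p$, and the measure $\Lambda_N$ does not involve the $Y_i$.

Call a vertex \emph{fixed} if it is pinned or is a leaf of $\mathcal T_N$. Let $\mathcal F_N$ consist of the pins, the $\xi_i$ and the $\Sigma_{ij}$ in $\mathcal T_N$, together with the $Y_i$ at fixed vertices. Given $\mathcal F_N$, the remaining $Y_i$ are jointly Gaussian, with density proportional to $\prod g_{\Sigma_{ij}}(Y_i-Y_j)$.

When $j$ is a child of $i$, or $\{i,j\}=o$, define $R^N_{ij}=0$ if $j$ is fixed, and otherwise
\begin{equation}\label{rec}
R^N_{ij}=\Big(\sum_{l\text{ child of }j}(\Sigma_{jl}+R^N_{jl})^{-1}\Big)^{-1}.
\end{equation}
Convolution of Gaussians adds their covariances, and multiplication adds the inverses. Integrating from the leaves inward, we find that the conditional law of $(Y_1,Y_2)$ is proportional to
\[
g_{R^N_{21}}(Y_1-c_1)\,g_\Sigma(Y_2-Y_1)\,g_{R^N_{12}}(Y_2-c_2).
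\]
Here $\Sigma=\Sigma_{12}$, the points $c_1,c_2$ are determined by $\mathcal F_N$, and $g_0$ is the Dirac mass. With $R=R^N_{21}+R^N_{12}$, the vector $Z=Y_2-Y_1$ thus has conditional covariance $\Sigma(\Sigma+R)^{-1}R$. Discarding the contribution of its mean, we obtain
\begin{equation}\label{ray}
\mathbb E[Z\cdot\Sigma^{-1}Z\mid\mathcal F_N]\geqslant s^N_1+s^N_2,
\end{equation}
where
\[
s^N_1=\tr\big((\Sigma+R)^{-1}R^N_{21}\big),\qquad s^N_2=\tr\big((\Sigma+R)^{-1}R^N_{12}\big).
\]
These two numbers are non-negative, and their sum is at most $d$.

\smallskip\noindent\textbf{Step 3}. \emph{Foster's identity.}
By induction from \eqref{rec}, the matrices $R^N_{ij}$ are non-decreasing in $N$. They are bounded by the sum of the matrices $\Sigma$ along a path from $j$ to a pinned descendant, and such a descendant exists almost everywhere. So they converge to limits $R_{ij}$. The limits vanish if $j$ is pinned and satisfy \eqref{rec} otherwise. Each $R_{ij}$ is a function of the branch beyond $j$, and this function depends only on the type of $j$. In particular, $s_1^N$ and $s_2^N$ converge to limits $s_1$ and $s_2$.

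For the $q+1$ neighbors $l$ of vertex $1$, put $T_l=(\Sigma_{1l}+R_{1l})^{-1}$ and $T=\sum_lT_l$. If vertex $1$ is pinned, then $s_1=0$. Otherwise $R_{21}=(T-T_2)^{-1}$, and
\[
s_1=\tr\big((T_2^{-1}+R_{21})^{-1}R_{21}\big)=\tr(T_2T^{-1}).
\]
The numbers $\tr(T_lT^{-1})$ add up to $d$. By (b), they all have the same conditional law given $x_1$, and they are independent of the pin at vertex $1$. The same reasoning applies at vertex $2$. Therefore
\begin{equation}\label{foster}
\mathbb E[s_1\mid x_1]=\frac{(1-\varepsilon)d}{q+1},\qquad\mathbb E[s_2\mid x_2]=\frac{(1-\varepsilon)d}{p+1}.
\end{equation}

\smallskip\noindent\textbf{Step 4}. \emph{Inserting the cut-off.}
To use \eqref{ray} we need a weight determined by $\mathcal F_N$. Fix a line of descent $i_0=1,i_1,i_2,\dots$, and let $\eta_N$ be the value of $\eta$ at the position of its first fixed vertex. Then
\[
|\eta_N-\eta(x_1)|\leqslant\Xi:=\sum_{j\geqslant1}\mathbf 1_{\{i_0,\dots,i_{j-1}\text{ are not pinned}\}}\,|\eta(x_{i_j})-\eta(x_{i_{j-1}})| .
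\]
By (a), $\int\Xi\,d\MM=\sum_{j\geqslant1}(1-\varepsilon)^jD\leqslant D/\varepsilon$.

Given $(x_1,x_2)$, the weight $\eta_N$ is independent of $\Sigma_{12}$. Hence \eqref{ray} and \eqref{mix2} give
\[
\int\eta_N(s_1^N+s_2^N)\,d\MM\leqslant\int\eta_N\,Z\cdot\Sigma^{-1}Z\,d\MM=\int\eta_N\,\vartheta(x_1^{-1}x_2)\,d\MM .
\]
Both $s_1^N+s_2^N$ and $\vartheta$ lie in $[0,Q]$. We replace $\eta_N$ by $\eta(x_1)$ on the two ends, and let $N\to\infty$ by dominated convergence. This yields
\begin{equation}\label{upper}
\int\eta(x_1)(s_1+s_2)\,d\MM\leqslant\int\eta(x)\vartheta(x^{-1}y)\,d\mu+\frac{2Q}\varepsilon D .
\end{equation}
By \eqref{foster}, $\int\eta(x_1)s_1\,d\MM=(1-\varepsilon)dE/(q+1)$. Since $\int\eta v^{p+1}\geqslant E-D$, we also have
\[
\int\eta(x_1)s_2\,d\MM\geqslant\int\eta(x_2)s_2\,d\MM-QD\geqslant\frac{(1-\varepsilon)d}{p+1}E-2QD .
\]
Inserting these in \eqref{upper} proves \eqref{goal}.
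\end{proof}

\begin{proposition}\label{proSub}
Let $\G$ be multilinear, $0<a<Q$, and let $p,q$ be positive integers with $pq>1$ and $\kappa>(Q-a)/Q$. Then \eqref{eqINT} has no positive continuous solution.
\end{proposition}

\begin{proof}
All constants in this proof are independent of the solution. Taking $\varepsilon$ small in Proposition \ref{proFoster}, we get $E\leqslant CD$. We choose $\eta=\rho^b$, where $\rho(x)=(1-|x|)_+$ and $b=1+\gamma_1+\gamma_2$. Let $0<\sigma<1$.

If $|x^{-1}y|\leqslant\sigma\max\{\rho(x),\rho(y)\}$, then $|\eta(x)-\eta(y)|\leqslant b\sigma(\eta(x)+\eta(y))$. These pairs contribute at most $b\sigma(2E+D)$ to $D$. For the other pairs we use $|\eta(x)-\eta(y)|\leqslant\eta(x)+\eta(y)$. By Lemma \ref{lemMass}, they contribute at most
\[
C\int_{B_1}\rho^b\big(u^q(\sigma\rho)^{-\gamma_1}+v^p(\sigma\rho)^{-\gamma_2}\big)\leqslant C_\sigma .
\]
Hence $D\leqslant C\sigma D+C_\sigma$. For small $\sigma$ we conclude that $D\leqslant C$, and so $\int_{B_{1/2}}u^{q+1}\leqslant C$. Applied to the solutions \eqref{scale}, this bound reads
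\[
\int_{B_{R/2}}u^{q+1}\leqslant CR^{Q-(q+1)\gamma_1}.
\]
Since $(q+1)\gamma_1=a/(1-\kappa)>Q$, letting $R\to\infty$ gives $u\equiv0$, a contradiction.
\end{proof}

\subsection{Existence results}

\begin{proposition}\label{proLift}
The equation $\Delta^mu=u^\alpha$ has a positive solution if $\alpha\leqslant1$. So does $\Delta^mu=-u^\alpha$ if $k\geqslant3$ and $\alpha<-1/(m-1)$.
\end{proposition}

\begin{proof}
The projection $\pi:\G\to V_1\simeq\R^k$ satisfies $\Delta(U\circ\pi)=(\Delta_{\R^k}U)\circ\pi$. We take for $U$ the solutions of Proposition \ref{propA}. For the first equation, these exist in every dimension by \cite{NNPY}.
\end{proof}

In $\R^n$, supercritical solutions come from shooting, degree theory and the Pohozaev identity \cite{LGZ}. We keep the last two ingredients and replace shooting by a blow-up argument.

\begin{proposition}\label{proEx}
Let $Q>2m$, $p,q\geqslant1$ and $\kappa\leqslant(Q-2m)/Q$. Then \eqref{eqSYS} has a bounded positive solution. If $p=q$, it has one with $u=v$.
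\end{proposition}

\begin{proof}
Note that $pq>1$. Write $I=I_{2m}$ and $K=K_{2m}$. If $V=Ig+b$ with $g\geqslant0$ and a constant $b\geqslant0$, then $|\nabla K|\leqslant CK/|x|$ implies
\begin{equation}\label{grad}
|\nabla V|\leqslant C\Big(L^{2m-1}\sup_{B_L(x_0)}g+\frac VL\Big)\quad\text{in }B_{L/2}(x_0).
\end{equation}
Let $\varrho$ be a homogeneous polynomial of degree $N>Q$ that is positive away from the origin, and put $w=1/(1+\varrho)$. Then $w$ is comparable to $(1+|x|)^{-N}$, and $|\nabla\log w|\leqslant C/(1+|x|)$.

\smallskip\noindent\textbf{Step 1}. \emph{The system $u=\lambda I(wv^p)$, $v=\lambda'I(wu^q)$ with $\lambda,\lambda'>0$ has no bounded positive solution.}

Multiplying $u$ and $v$ by constants, we may assume $\lambda=\lambda'=1$. Both functions are comparable to $(1+|x|)^{2m-Q}$. They are locally Lipschitz by \eqref{grad}, hence smooth. For $R\geqslant1$, the functions $R^{Q-2m}u\circ\delta_R$ and $R^{Q-2m}v\circ\delta_R$ are bounded above and below on a fixed annulus. There they solve a system of the same form, whose weights are bounded in $C^\infty$. By interior estimates, $\mathcal Zu$ and $\mathcal Zv$ are bounded, where $\mathcal Z$ is the generator of the dilations.

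By the symmetry and homogeneity of $K$,
\[
\int wu^q\,(u\circ\delta_r)=r^{2m-Q}\int wv^p\,(v\circ\delta_{1/r}).
\]
Let $E_0>0$ be the common value at $r=1$. Differentiating at $r=1$ and integrating by parts, we find
\[
\big(Q\kappa-(Q-2m)\big)E_0=-\int\mathcal Zw\Big(\frac{u^{q+1}}{q+1}+\frac{v^{p+1}}{p+1}\Big).
\]
The right-hand side is positive because $\mathcal Zw=-N\varrho w^2$. This contradicts the assumption on $\kappa$.

\smallskip\noindent\textbf{Step 2}. \emph{Approximate solutions.}

The operator $g\mapsto I(wg)$ is compact from $L^\infty$ to $C_0(\G)$. Consider the map
\[
(u,v)\mapsto\Big(\frac{I(wv^p)+1/j}{\|I(wv^p)+1/j\|_\infty},\ \frac{I(wu^q)+1/j}{\|I(wu^q)+1/j\|_\infty}\Big)
\]
on pairs of continuous functions with values in $[0,1]$. If $p=q$, we restrict it to pairs with $u=v$. Schauder's theorem gives
\[
u_j=\lambda_j\big(I(wv_j^p)+1/j\big),\quad v_j=\lambda_j'\big(I(wu_j^q)+1/j\big),\quad\max u_j=\max v_j=1,
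\]
with $\lambda_j,\lambda_j'\geqslant c$. Passing to a subsequence and exchanging the two equations if needed, we assume $\lambda_j\geqslant\lambda'_j$. By Step 1 and compactness, $\lambda_j\to\infty$.

Let $v_j(x_j)=1$ and $R_j=1+|x_j|$, and define $r_j$ by $\lambda_jw(x_j)r_j^{2m}=1$. We claim that $r_j/R_j\to0$. Otherwise, along a subsequence, $\lambda_j'w\leqslant CR_j^{-2m}$ on $B_{R_j/2}(x_j)$. Then \eqref{grad} gives $v_j\geqslant1/2$ on $B_{cR_j}(x_j)$. For $z\in B_1$ and any $y$, the average of $K(x^{-1}y)$ over $x\in B_{2R_j}$ is at most $CK(z^{-1}y)$. Hence $v_j\geqslant c\,\overline{v_j}(2R_j)\geqslant c$ on $B_1$. It follows that $1\geqslant u_j(0)\geqslant c\lambda_j$, a contradiction.

\smallskip\noindent\textbf{Step 3}. \emph{The limit.}

The functions $U_j(x)=u_j(x_j\delta_{r_j}x)$ and $V_j(x)=v_j(x_j\delta_{r_j}x)$ take values in $[0,1]$ and satisfy
\[
U_j=I(W_jV_j^p)+b_j,\qquad V_j=\theta_jI(W_jU_j^q)+b_j',\qquad V_j(0)=1.
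\]
Here $b_j,b'_j\geqslant0$ are constants, $\theta_j=\lambda_j'/\lambda_j\leqslant1$, and $W_j\to1$ locally uniformly by the claim. By \eqref{grad}, a subsequence converges locally uniformly to a solution of
\[
(-\Delta)^mU=V^p,\qquad(-\Delta)^mV=\theta U^q,\qquad V(0)=1.
\]
Fatou's lemma gives $1\geqslant U\geqslant I(V^p)>0$ and $V\geqslant\theta I(U^q)$.

If $\theta=0$, then \eqref{grad} shows that $|\nabla V|\leqslant C/L$ in $B_{L/2}$ for every $L$. Thus $V\equiv1$ and $I(V^p)=\infty$, which is impossible. Therefore $\theta>0$, and suitable multiples of $U$ and $V$ solve \eqref{eqSYS}. If $p=q$, then $\theta=1$ and $U=V$.
\end{proof}

\section{Non-integer exponents}\label{secReal}

The Liouville property persists near each subcritical integer.

\begin{proposition}
Let $\G$ be multilinear, $Q>2m$, and let $\alpha_0\in(1,\ps)$ be an integer. Then $(-\Delta)^mu=u^\alpha$ has no positive solution for any real $\alpha$ sufficiently close to $\alpha_0$.
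\end{proposition}

\begin{proof}
Suppose that $u_j$ are positive solutions with exponents $\alpha_j\to\alpha_0$, and put $M_j=u_j^{(\alpha_j-1)/2m}$. As in the doubling lemma of \cite{PQS}, there is $x_j$ such that $M_j\leqslant2M_j(x_j)$ on $B_{j/M_j(x_j)}(x_j)$. Indeed, otherwise we could construct a Cauchy sequence along which $M_j$ is unbounded.

After a translation and a rescaling, we have $u_j(0)=1$ and $u_j\leqslant C$ on $B_j$. By Lemma \ref{lemRep} and \eqref{grad}, a subsequence converges locally uniformly to a non-trivial non-negative solution with exponent $\alpha_0$. This contradicts Theorem \ref{thmSys}(i).
\end{proof}

For a general real exponent, a power of the solution survives at each interior vertex in Step 2 of the proof of Proposition \ref{proFoster}, and the field is no longer Gaussian. We do not know whether Theorem \ref{thmSys}(i) holds for all real $p$ and $q$, even on $\Hn^n$.

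\end{document}
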